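# Superradiant instabilities for general rotating black holes and for black holes with scalar hair

Claude

*Autonomous unpublished manuscript*

**Abstract.** In [20] and [18], exponentially growing modes were constructed on subextremal Kerr spacetimes, for the Klein–Gordon equation and for the wave equation with a short-range potential. Both constructions separate variables and keep the metric fixed. The natural candidates for the end state of such an instability are the black holes with scalar hair of [13, 1], for which neither simplification is available. This raises the question of whether those black holes are stable.

We prove three instability theorems. First, on every stationary, axisymmetric, circular, asymptotically flat black hole with positive mass and a non-degenerate rotating spherical horizon, the Klein–Gordon equation has growing modes, for every positive field mass and in the presence of any short-range potential. Second, such a black hole solving the Einstein–scalar field equations, with hair of any size, is nonlinearly unstable if the theory contains a massive field which the hair does not excite. Third, hairy black holes bifurcating from Kerr are linearly and nonlinearly unstable near the bifurcation point, even when every field is excited. The nonlinear instability is realised by smooth solutions which converge exponentially to the black hole in the infinite past.

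## 1 Introduction

The wave equation on a subextremal Kerr exterior has no growing modes [25] and no real modes [21], and its solutions decay [4]. The Kerr family is also nonlinearly stable in vacuum [14, 22]. These results hold in spite of *superradiance*: a wave $e^{-i\omega t+im\varphi}$ with $0<\omega<m\Omega_H$, where $\Omega_H$ is the angular velocity of the horizon, draws energy from the black hole.

If such a wave is prevented from escaping, it should grow exponentially [19, 26, 6]. Shlapentokh-Rothman [20] proved this on Kerr for an open set of Klein–Gordon masses. Moschidis [18] proved it for suitable compactly supported potentials $V\ge0$, and for suitable deformations of the Kerr metric.

To ask what becomes of the black hole, one must couple the field to gravity. We consider, in $3+1$ dimensions,
$$
\mathrm{Ric}(g)=d\phi\cdot d\phi+U(\phi)\,g,\qquad \Box_g\phi=\nabla U(\phi),\qquad \phi:\mathcal M\to\mathbb R^d. \tag{1.1}
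$$
Here $U$ is smooth, $U(0)=0$, $\nabla U(0)=0$, and $\nabla^2U(0)$ is positive definite. The Einstein–Klein–Gordon system for one complex field is the case $d=2$, $U=\frac12\mu^2|\phi|^2$.

That system has *hairy black holes*, with a stationary metric and a time-periodic field which co-rotates with the horizon. Herdeiro and Radu [13] found them numerically, and Chodosh and Shlapentokh-Rothman [1] constructed them as bifurcations from Kerr. For vector fields, simulations show the superradiant instability saturating near a state of this kind [8]. Numerical evidence that the scalar solutions are themselves unstable was given in [9], see also [5], through the study of a decoupled Klein–Gordon equation on the hairy background. We know of no rigorous result on their stability.

### 1.1 Theorem 1: Growing modes on every rotating black hole

Our first result uses no field equations, no separation of variables, and no assumption on the ergoregion or the trapped set.

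**Theorem 1** (short version). *Let $g$ be a rotating black hole in the sense of Section 3.1. Let $V$ be a real, stationary, axisymmetric potential with $V=\mu^2+o(r^{-1})$ for some $\mu>0$. Then $\Box_g\psi-V\psi=0$ has an exponentially growing mode for every sufficiently large azimuthal number.*

In particular, the decoupled equation studied in [9, 5] is unstable on every such hairy background.

### 1.2 Theorem 2: Nonlinear instability for hair of arbitrary size

**Theorem 2** (short version). *Suppose that $U$ is even in the last component $\phi_d$. Then every rotating black hole solution of (1.1) with $\phi_d\equiv0$ is nonlinearly unstable.*

The hair need not be small. Thus adding one minimally coupled massive scalar field to the theory, of any mass, destabilises all of its rotating black holes at once.

### 1.3 Theorem 3: Instability of the hairy black holes near Kerr

In the model with one complex field there is no unexcited direction, and perturbations of the field are coupled to those of the metric at linear order.

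**Theorem 3** (short version). *In any family of hairy black holes bifurcating from a rotating subextremal Kerr spacetime, all members close enough to Kerr are linearly and nonlinearly unstable. The number of independent growing solutions of the linearised equations, modulo gauge, tends to infinity at the bifurcation point.*

So the hairy branch does not acquire stability at the bifurcation.

### 1.4 Discussion

**Earlier methods.** The growing modes of [20, 18], and those of Dold on Kerr–AdS [7], are obtained by perturbing a real mode of an ordinary differential equation. Energy arguments such as [10] apply to general black holes in AdS, but yield non-decay rather than modes.

Our proof of Theorem 1 passes from a quasimode to a pole of the resolvent, an idea we take from Tang and Zworski [23]. The sign of the horizon flux replaces their use of self-adjointness, and it places the pole in the *upper* half-plane. The Fredholm theory follows Vasy [24] and Warnick [27], and rests on the red-shift effect [3]. For the nonlinear step we use high order approximate solutions, as in Grenier [11], and solve from infinite time, as in [2]. Our treatment of the gauge by means of the Bianchi identity is influenced by [15], but it needs no mode stability statement.

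**The smallness in Theorem 3.** When the hair couples to the perturbation, a bound wave can also emit gravitational radiation, which competes with the gain at the horizon. As the hair grows, a growing mode may therefore leave the upper half-plane through a real mode, of the kind constructed in [18]. We make no claim about large hair in the one-field model. We also do not describe the end state of the instability.

**A question from [18].** It was asked there whether an asymptotically flat black hole can have both normally hyperbolic trapping and a growing mode for $\Box\psi=0$. We note in passing that it can. The destabilising potential of [18] has the form $V=v(r)/(r^2+a^2\cos^2\theta)$, with $v\geq0$ compactly supported. Solve $((r^2-2Mr+a^2)\Theta')'=v\Theta$ with $\Theta=1$ near the horizon. Then $\Theta$ increases to a finite limit at the rate $O(r^{-1})$, and $\Box_{\Theta^2g}(\psi/\Theta)=\Theta^{-3}(\Box_g-V)\psi$. So $\Theta^2g$ is asymptotically flat, has the null geodesics of Kerr, and has a growing mode.

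### 1.5 Outline of the paper

Section 2 fixes notation. Section 3 defines the spacetimes and states the properties of the resolvent, which are proved in Appendix A. Theorems 1, 2 and 3 are stated in detail and proved in Sections 4, 5 and 6 respectively.

## 2 Conventions on constants and function spaces

The letters $C$ and $c$ denote positive constants which may change from line to line. We write $O(m^{-\infty})$ for a quantity which is $O(m^{-J})$ for every $J$.

We set $\Sigma=\{x\in\mathbb R^3: r=|x|\ge r_+\}$ and $\rho=r-r_+$. Tensors are measured by their Cartesian components. For integers $s,k\ge0$, let $H^{s,k}=\langle x\rangle^{-k}H^s(\Sigma)$, with norm $\|\cdot\|_{s,k}$ and no boundary condition, and let $\mathscr S=\bigcap H^{s,k}$.

A time-dependent tensor is $O(e^{b\tau})$ if each of its $\tau$-derivatives obeys this bound in each $H^{s,k}$ as $\tau\to-\infty$. It is $O(e^{\infty\tau})$ if this holds for every $b$.

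## 3 Basic properties of the spacetimes

### 3.1 Rotating black holes

Let $\Phi=\partial_\varphi$ generate rotations about the $x^3$-axis, and let $T=\partial_t$. A *rotating black hole* is a metric on $\mathbb R\times\{r>r_+\}$ of the form
$$
g=-N^2dt^2+\gamma_{ij}(dx^i-\Omega\Phi^i dt)(dx^j-\Omega\Phi^jdt),
$$
where $N>0$, $\Omega$ and the Riemannian metric $\gamma$ are smooth, $t$-independent and axisymmetric, and satisfy the following conditions.

**(A1)** The functions $n=N^2/\rho$ and $\Omega$ extend smoothly to $\Sigma$, with $n>0$. For some constant $\kappa>0$, the tensor $\gamma-\frac{n}{4\kappa^2\rho}dr^2$ extends smoothly to $\Sigma$ and induces a Riemannian metric on the sphere $\{r=r_+\}$.

**(A2)** On that sphere, $\Omega$ equals a constant $\Omega_H\neq0$. We orient $\Phi$ so that $\Omega_H>0$.

**(A3)** As $r\to\infty$, we have $N^2=1-2M/r+O(r^{-2})$ with $M>0$, $\Omega=O(r^{-3})$ and $\gamma_{ij}=\delta_{ij}+O(r^{-1})$. All derivatives of the error terms obey the same bounds.

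Condition (A1) expresses the regularity of a horizon with surface gravity $\kappa$. Kerr with $0<|a|<M$, in Boyer–Lindquist coordinates, is an example.

*Regular coordinates* are obtained by replacing $t$ and $\varphi$ with
$$
\tau=t+r_*(r),\qquad \varphi^*=\varphi+\Omega_Hr_*(r),\qquad r_*'=\frac{\chi_0(\rho)}{2\kappa\rho}.
$$
Here $r_*=0$ for large $r$, and $\chi_0$ is $1-C\rho$ times a cutoff to a small neighbourhood of $\rho=0$. By (A1), $g$ extends smoothly in these coordinates to the future horizon $\mathcal H^+=\{r=r_+\}$. For $C$ large, $d\tau$ is uniformly timelike. Near $\mathcal H^+$,
$$
g^{rr}=\frac{4\kappa^2\rho}{n}+O(\rho^2),\qquad g^{r\tau}=\frac{2\kappa}{n}+O(\rho). \tag{3.1}
$$

### 3.2 Hairy black holes and nonlinear instability

A *hairy black hole* is a solution $(g,\phi)$ of (1.1) in which $g$ is a rotating black hole, $\phi$ is smooth up to $\mathcal H^+$, $\phi$ and all its derivatives are $O(r^{-2})$, and
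$$
\Phi\phi=A\phi,\qquad (T+\Omega_H\Phi)\phi=0 .
$$
Here $A$ is an antisymmetric matrix with $e^{2\pi A}=I$, and $U$ is invariant under the group generated by $A$. We allow $\phi=0$.

**Definition.** A hairy black hole is *nonlinearly unstable* if, for some $\beta>0$ and $\tau_0\in\mathbb R$, there is a smooth solution $(\hat g,\hat\phi)$ of (1.1) on
$$
\mathcal R=\{\tau<\tau_0,\ r>r_+-e^{\beta\tau}\}
$$
with the following properties.

1. The level sets of $\tau$ are spacelike, and no future-directed causal curve enters $\mathcal R$ through its inner boundary.
2. On $\Sigma$, we have $(\hat g,\hat\phi)-(g,\phi)=O(e^{\beta\tau})$.
3. There are a compact set $\mathcal K\subset\mathcal R\cap\{r>r_+\}$ and $c_0>0$ such that
$$
\|(\hat g,\hat\phi)-(\Psi^*g,O\,\Psi^*\phi)\|_{C^3(\mathcal K)}\ge c_0
$$
for every $O\in O(d)$ and every embedding $\Psi$ of a neighbourhood of $\mathcal K$ into the black hole spacetime.

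The data induced on $\{\tau=-S\}$ then approach those of the black hole in $\mathscr S$ as $S\to\infty$. Yet each of their developments contains the region $\mathcal K$, on which it differs from the black hole by at least $c_0$ in every gauge.

### 3.3 Modes and the resolvent

We consider functions, 1-forms, and pairs $u=(h,\psi)$ consisting of a symmetric 2-tensor and an $\mathbb R^d$-valued function, all complexified. On functions and 1-forms, $\mathbf T$ and $\boldsymbol\Phi$ denote the Lie derivatives along $T$ and $\Phi$. On pairs we set
$$
\mathbf T(h,\psi)=(\mathcal L_Th,\,T\psi+\Omega_HA\psi),\qquad \boldsymbol\Phi(h,\psi)=(\mathcal L_\Phi h,\,\Phi\psi-A\psi).
$$
Both operators annihilate $(g,\phi)$. We identify $\mathbf T$-invariant sections with their restrictions to $\{\tau=0\}$. A subscript $m$ on a function space imposes $\boldsymbol\Phi v=imv$.

A *generalised mode of type $(\omega,m)$* is a finite sum $e^{-i\omega\tau}\sum_j\tau^jv_j$ with $v_j\in\mathscr S_m$. It is a *mode* if only $j=0$ occurs. Generalised modes are exactly the residues
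$$
\operatorname{Res}_{\sigma=\omega}\,e^{-i\sigma\tau}v(\sigma)
$$
of meromorphic $\mathscr S_m$-valued functions $v$. Such a residue vanishes if and only if $v$ is holomorphic at $\omega$. For an operator $\mathcal P$ commuting with $\mathbf T$ and $\boldsymbol\Phi$, we write $\mathcal P(\sigma)=e^{i\sigma\tau}\mathcal Pe^{-i\sigma\tau}$.

Such an operator is *admissible* if, after multiplication by a constant invertible diagonal matrix:

- it equals $\Box_g$ plus lower order terms which are smooth up to $\mathcal H^+$;
- its coefficients converge at infinity, with all derivatives, to those of $\Box_{\mathrm{Mink}}-\mathsf M$, where $\mathsf M\geq0$ is a constant symmetric matrix commuting with $A$.

A family of hairy black holes, with $r_+$ and $A$ fixed, *converges* if the following hold. The constant $\kappa$, the field $\phi$ and the smooth quantities in (A1) converge in $C^\infty$ on compact subsets of $\Sigma$. Near infinity, $g$ and $\phi$ converge uniformly with all derivatives.

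**Proposition 3.1.** *Let $\mathcal P$ be admissible. There is an $s_0$ such that the following hold for $s\ge s_0$, $k\ge0$, $m\in\mathbb Z$ and $\operatorname{Im}\sigma>0$.*

*(a) The operator $\mathcal P(\sigma):\{v\in H^{s,k}_m:\mathcal P(0)v\in H^{s-1,k}_m\}\to H^{s-1,k}_m$ is Fredholm of index zero, and its inverse is meromorphic in $\sigma$. If $v$ is in this domain and $\mathcal P(\sigma)v\in\mathscr S$, then $v\in\mathscr S$. For $\Box_g-V$ with $V\to\mu^2>0$, all this also holds in a neighbourhood of the real interval $(-\mu,\mu)$.*

*(b) Let $\mathcal P_\epsilon$ be admissible on a convergent family, with coefficients converging to those of $\mathcal P_0$ uniformly with all derivatives. If $\mathcal P_0(\sigma)$ is invertible on a compact set, then so is $\mathcal P_\epsilon(\sigma)$ for small $\epsilon$, with inverses $H^{s-1,k}_m\to H_m^{s,k}$ bounded uniformly. The same is true after adding finitely many scalar unknowns and equally many linear conditions, with smooth, compactly supported, convergent coefficients.*

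## 4 Proof of Theorem 1

### 4.1 Detailed statement and sketch of the proof

**Theorem 1** (detailed version). *Let $g$ be a rotating black hole and let $\mu>0$. Let $V$ be a real axisymmetric function on $\Sigma$, with all derivatives bounded and $V=\mu^2+o(r^{-1})$. Then, for every sufficiently large $m$, the equation $\Box_g\psi=V\psi$ has a non-zero mode solution of type $(\omega,m)$ with*
$$
\mu/2<\operatorname{Re}\omega<\mu,\qquad \operatorname{Im}\omega>0 .
$$

In this section we use the coordinates $(t,\varphi)$, and all functions have azimuthal number $m$. We write $\omega=\alpha+i\eta$, with $\mu/2\le\alpha<\mu$ and $0\le\eta\le\mu$. We take $m$ large, and constants are independent of $m$ and $\omega$.

For $\psi=e^{-i\omega t}u$, the equation becomes $P(\omega)u=0$, where
$$
P(\omega)u=-N\operatorname{div}_\gamma(N\nabla u)+N^2Vu-(\omega-m\Omega)^2u .
$$
We use the inner product of $L^2(N^{-1}d\mathrm{vol}_\gamma)$, linear in its first argument, with norm $\|\cdot\|$. We call $u$ *regular* if
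$$
u=e^{-i(\omega-m\Omega_H)r_*}\tilde u\quad\text{with }\tilde u\in H^{s,0}\text{ for all }s .
$$
Proposition 3.1 applies to $P(\omega)$ on regular functions, and $P(\omega)^{-1}$ denotes the resulting inverse.

**Sketch of the proof.** For large $m$, the horizon and the co-rotating part of the ergoregion are surrounded by a potential barrier. Outside the barrier, the attraction of the mass $M$ produces a bound state at a real frequency $\omega_c<\mu$. We test the resolvent against this state and integrate around a half-disc containing $\omega_c$. Superradiance gives the contribution of the diameter a sign. The contribution of the arc can be computed, and it has strictly the same sign. By Cauchy's theorem, the half-disc must contain a pole.

### 4.2 The main lemmas

**Lemma 4.1.** *Let $u$ be regular. Then*
$$
\operatorname{Im}\langle P(\omega)u,u\rangle=
\begin{cases}2\eta\,\langle(m\Omega-\alpha)u,u\rangle,&\eta>0,\\[2pt]
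(m\Omega_H-\alpha)\int_{r=r_+}|\tilde u|^2\,dA,&\eta=0 .\end{cases} \tag{4.1}
$$
*Moreover, $P(\alpha)$ is invertible.*

*Proof.* Integrate by parts over $\{\rho>\rho_1\}$ and let $\rho_1\to0$. We have $|u|^2=O(\rho^{\eta/\kappa})$ and $N|dr|_\gamma\,r_*'\to1$, which gives (4.1).

Suppose that $P(\alpha)u=0$. Since $m\Omega_H>\mu$, (4.1) shows that $\tilde u=0$ at $\rho=0$. Up to a positive factor, the equation for $\tilde u$ reads
$$
\rho\,\partial_\rho^2\tilde u+\big(1-i(\alpha-m\Omega_H)/\kappa+O(\rho)\big)\partial_\rho\tilde u+(\text{a tangential operator})\,\tilde u=0,
$$
as in (A.1) below. By induction, $\tilde u$ vanishes to infinite order at $\rho=0$.

With $y=\sqrt\rho$, the operator $P(\alpha)$ is an elliptic combination of $y\partial_y$ and $y\nabla_{S^2}$, with smooth coefficients and real principal part. By Mazzeo's theorem [17], a solution of such a second order equation which vanishes to infinite order at $y=0$ vanishes near $y=0$. Elliptic unique continuation then gives $u=0$. Invertibility follows since the index is zero. ∎

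Let $\varpi=\Omega|\Phi|_\gamma/N$, so that $g(T,T)=-N^2(1-\varpi^2)$. The set
$$
E=\{r=r_+\}\cup\{\varpi\ge1\}
$$
is compact, and $\Omega>0$ on it. Let $D$ be the Euclidean distance from $E$. Fix $D_0>0$ so small that $\Omega\ge c$ on $\Sigma_-$, where
$$
\Sigma_-=\{D<4D_0\},\qquad \Sigma_+=\{D>D_0\}.
$$
On $\Sigma_+$ we have $N\sim1$ and $\varpi\le1-c$. The overlap $\Sigma_+\cap\Sigma_-$ is the barrier. All cutoffs below are axisymmetric and independent of $m$. We will repeatedly use $|\nabla u|\ge m|u|/|\Phi|_\gamma$.

**Lemma 4.2.** *Let $\chi,\chi'$ be cutoffs supported in $\Sigma_-$, with $\chi'=1$ near $\operatorname{supp}\chi$. If $\chi'u\in H^1_0(\Sigma_+)$, then for every $J$, with norms taken over $\Sigma_+$,*
$$
\|\chi u\|_{H^1}\le C_J\big(\|\chi'P(\omega)u\|+m^{-J}\|\chi'u\|\big).
$$

*Proof.* On the barrier we have $0\le\varpi\le1-c$ and $\operatorname{Re}(\omega-m\Omega)^2\le m^2\Omega^2+Cm$. Hence
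$$
\operatorname{Re}\langle P(\omega)u,\chi^2u\rangle+\big\|N|\nabla\chi|u\big\|^2\ge c\big(\|\nabla(\chi u)\|^2+m^2\|\chi u\|^2\big).
$$
This gains a factor $m^{-1}$ in $L^2$ at the cost of enlarging the cutoff. Iterate along a chain of cutoffs between $\chi$ and $\chi'$. ∎

Let $P_+(\omega)$ be the Dirichlet realisation of $P(\omega)$ on $\Sigma_+$. It is self-adjoint for real $\omega$. Set
$$
Q_\alpha[v]=\langle(\alpha-m\Omega)v,v\rangle .
$$

**Lemma 4.3.** *There are real numbers $\mu/2<\alpha_1<\omega_c<\alpha_2<\mu$, and a function $v_0$ with $\|v_0\|=1$, such that*
$$
P_+(\omega_c)v_0=0,\qquad Q_{\omega_c}[v_0]\ge c,\qquad |\omega_c-\alpha_i|\ge cm^{-22}.
$$
*On the upper semicircle $\mathcal C$ with diameter $[\alpha_1,\alpha_2]$, every $v$ in the domain of $P_+$ satisfies*
$$
\|v\|\le Cm^{23}\|P_+(\omega)v\|. \tag{4.2}
$$

*Proof.* **Step 1: a positivity estimate.** The set $E'=\{\varpi\le-1\}$ is a compact subset of $\{r>r_+\}$, on which $\Omega<0$. Choose a cutoff $\vartheta$ which vanishes near $E'$, such that $\Omega\le-c$ on $\operatorname{supp}(1-\vartheta)$. If $E'$ is empty, take $\vartheta=1$. Put
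$$
w=\alpha-m\Omega,\qquad Y=N^2\big(m^2|\Phi|_\gamma^{-2}+V\big)-w^2 .
$$
On $\Sigma_+\cap\operatorname{supp}\vartheta$ we have $|\varpi|\le1-c$, and therefore $Y\ge c\,m^2N^2|\Phi|_\gamma^{-2}-C$.

We claim that, for a small fixed $b>0$,
$$
2w+b\vartheta^2Y-bN^2|\nabla\vartheta|^2\ge c\quad\text{on }\Sigma_+ .
$$
Where $w\ge\mu/4$ this is clear, since the last two terms are together at least $-Cb$. Where $w<\mu/4$, we have $m\Omega>\mu/4$. There $\vartheta=1$ locally, and $r\le Cm^{1/3}$ by (A3). So $mN/|\Phi|_\gamma\ge cm^{2/3}$. Since $|w|\le mN/|\Phi|_\gamma+\mu$, the term $bY$ dominates. This proves the claim.

Integrating by parts, and using $\operatorname{Re}P(\omega)=P(\alpha)+\eta^2$, we obtain
$$
2Q_\alpha[v]+b\operatorname{Re}\langle P_+(\omega)v,\vartheta^2v\rangle\ge c\|v\|^2 . \tag{4.3}
$$
This has two consequences. First, $\operatorname{Im}\langle P_+(\omega)v,v\rangle=-2\eta Q_\alpha[v]$, so that
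$$
\|v\|\le C\eta^{-1}\|P_+(\omega)v\|. \tag{4.4}
$$
Second, a normalised eigenfunction of $P_+(\alpha)$ with a sufficiently small eigenvalue has $Q_\alpha\ge c$. The derivative of that eigenvalue with respect to $\alpha$ is $-2Q_\alpha$, so it is at most $-c$.

**Step 2: counting eigenvalues.** For $r$ larger than a fixed $R$, half of the centrifugal term dominates $2\alpha m|\Omega|+m^2\Omega^2$. Hence
$$
\langle P_+(\alpha)v,v\rangle\ge c\|\nabla v\|^2+\big\langle(\mu^2-\alpha^2-C/r-Cm^2\mathbf 1_{r\le R})v,v\big\rangle .
$$
The Cwikel–Lieb–Rozenblum inequality bounds the number of negative eigenvalues of $-\Delta-W$ on $\mathbb R^3$ by $C\int W_+^{3/2}$. So the spectrum of $P_+(\alpha)$ below $\frac12(\mu^2-\alpha^2)$ consists of at most
$$
C\big(m^3+(\mu-\alpha)^{-3/2}\big) \tag{4.5}
$$
eigenvalues.

For a lower bound, put $\ell=m^8$. Consider the functions $e^{im\varphi}f_1(\theta)f_2(r)$, with $f_1$ fixed and supported away from the axis, and with $f_2$ in the span of the first $j$ Dirichlet eigenfunctions of $[\ell,2\ell]$. By (A3) and the assumption on $V$, they satisfy
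$$
\langle P_+(\alpha)v,v\rangle\le\Big(C\,\frac{j^2+m^2}{\ell^2}+\mu^2-\alpha^2-\frac{M\mu^2}{2\ell}\Big)\|v\|^2 .
$$
Thus, for a small fixed $c_1>0$, the operator $P_+(\alpha)$ has at least $cm^4$ negative eigenvalues whenever $\mu-\alpha\le2c_1m^{-8}$.

**Step 3: choice of the endpoints.** On the interval $\mu/2\le\alpha\le\mu-c_1m^{-8}$, by (4.5), at most $Cm^{12}$ of the ordered eigenvalues ever meet $[-m^{-21},m^{-21}]$. They are Lipschitz in $\alpha$. By Step 1, each of them lies in that window for a set of $\alpha$ of measure at most $Cm^{-21}$.

The union of these sets has measure $O(m^{-9})$. Outside it we can therefore choose
$$
\alpha_1\in(\mu/2,\,3\mu/4),\qquad \alpha_2\in(\mu-2c_1m^{-8},\,\mu-c_1m^{-8}).
$$
Then $\|P_+(\alpha_i)^{-1}\|\le m^{21}$.

There are at most $Cm^3$ negative eigenvalues at $\alpha_1$, and at least $cm^4$ at $\alpha_2$. So some eigenvalue vanishes at a point $\omega_c\in(\alpha_1,\alpha_2)$. Let $v_0$ be a corresponding eigenfunction. By (4.3), $Q_{\omega_c}[v_0]\geq c$.

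Finally, $\|P_+(\omega)-P_+(\omega')\|\le Cm|\omega-\omega'|$. This gives $|\omega_c-\alpha_i|\ge cm^{-22}$, and it gives (4.2) on the part of $\mathcal C$ where $\eta\le m^{-23}$. On the rest of $\mathcal C$, use (4.4). ∎

**Lemma 4.4.** *Let $\omega\in\mathcal C$ with $\eta>0$. Let $u$ be regular, and suppose that $f=P(\omega)u$ is supported in $\{D\ge2D_0\}$. Then*
$$
\|u\|_{L^2(D\ge2D_0)}\le Cm^{23}\eta^{-1}\|f\| .
$$

*Proof.* Let $X$ be the left-hand side, and let $Z=\|u\|_{L^2(\Sigma_-)}$. Take a cutoff $\zeta'$ supported in $\Sigma_+$ and equal to $1$ on $\{D\ge2D_0\}$. Apply (4.2) to $\zeta'u$, and estimate $[P,\zeta']u$ by Lemma 4.2. This gives
$$
X\le Cm^{23}\|f\|+O(m^{-\infty})Z .
$$
On $\Sigma_-$ we have $m\Omega-\alpha\ge1$, and $|m\Omega-\alpha|\le Cm$ everywhere. So (4.1) gives $Z^2\le CmX^2+\eta^{-1}\|f\|X$, and hence
$$
Z\le CmX+\eta^{-1}\|f\| .
$$
Substitute this into the first inequality and absorb the term containing $X$. ∎

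### 4.3 Conclusion of the proof

Suppose that there is no mode as in Theorem 1. By Lemma 4.1 and Proposition 3.1, $P(\omega)$ is then invertible on the closed half-disc bounded by $\mathcal C$ and $[\alpha_1,\alpha_2]$.

Let $\zeta$ be a cutoff with $\zeta=0$ on $\{D\le2D_0\}$ and $\zeta=1$ on $\{D\ge3D_0\}$. Set
$$
v=\zeta v_0,\qquad e=P(\omega_c)v=[P,\zeta]v_0 .
$$
By Lemma 4.2, $\|e\|=O(m^{-\infty})$ and $Q:=Q_{\omega_c}[v]\ge c$. With $f_\omega=(\omega+\omega_c-2m\Omega)v$, we have
$$
P(\omega)v=e+(\omega_c-\omega)f_\omega. \tag{4.6}
$$
The function
$$
F(\omega)=\langle P(\omega)^{-1}f_\omega,\ f_{\bar\omega}\rangle
$$
is holomorphic near the closed half-disc.

On the diameter, $F(\alpha)=\langle u,P(\alpha)u\rangle$ with $u=P(\alpha)^{-1}f_\alpha$. Since $\alpha<m\Omega_H$, (4.1) gives
$$
\operatorname{Im}F(\alpha)\le0. \tag{4.7}
$$
On the arc, (4.6) and Lemmas 4.3 and 4.4 give
$$
F(\omega)=\frac{\langle v,f_{\bar\omega}\rangle-\langle P(\omega)^{-1}e,f_{\bar\omega}\rangle}{\omega_c-\omega}
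=\frac{2Q}{\omega_c-\omega}-\|v\|^2+\eta^{-1}O(m^{-\infty}). \tag{4.8}
$$

Let $p(\omega)=(\omega-\alpha_1)(\alpha_2-\omega)$. It is non-negative on the diameter, and $|p|=(\alpha_2-\alpha_1)\eta$ on $\mathcal C$. So multiplication by $p$ removes the factor $\eta^{-1}$ in (4.8).

The main term of (4.8), multiplied by $p$, is real on the real axis. Hence the imaginary part of its integral over $\mathcal C$ equals $\pi$ times its residue at $\omega_c$. Cauchy's theorem and (4.7) now give
$$
0=\operatorname{Im}\int_{\alpha_1}^{\alpha_2}Fp\,d\alpha+\operatorname{Im}\int_{\mathcal C}Fp\,d\omega\le-2\pi Q\,p(\omega_c)+O(m^{-\infty}).
$$
Since $Q\,p(\omega_c)\ge cm^{-44}$, this is impossible for large $m$. ∎

## 5 Proof of Theorem 2

**Theorem 2** (detailed version). *Suppose that $U$ is even in $\phi_d$, and let $e_d$ be the last basis vector of $\mathbb R^d$. Let $(g,\phi)$ be a hairy black hole with $\phi_d\equiv0$ and $Ae_d=0$. Then $(g,\phi)$ is nonlinearly unstable.*

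We first show that any growing solution of the linearised equations is the leading term of an exact solution.

### 5.1 The linearised equations with a source

Write (1.1) as $\mathcal E=0$, where
$$
\mathcal E(g,\phi)=\big(\mathrm{Ric}-d\phi\cdot d\phi-Ug,\ \ \Box_g\phi-\nabla U\big).
$$
For every pair $(g,\phi)$, the Bianchi identity gives $\mathcal B_{g,\phi}\,\mathcal E(g,\phi)=0$, where
$$
\mathcal B_{g,\phi}(S,f)=\operatorname{div}\big(S-\tfrac12g\operatorname{tr}S\big)+f\cdot d\phi .
$$
Fix a hairy black hole, and let $\mathcal E'$ be the linearisation of $\mathcal E$ there. Then $\mathcal B\mathcal E'=0$. Define
$$
\mathcal W(h,\psi)=\operatorname{div}\big(h-\tfrac12g\operatorname{tr}h\big),\qquad \mathcal DW=(\nabla_{(a}W_{b)},\,0),
$$
$$
L=\mathcal E'-\mathcal D\mathcal W,\qquad \Box_1=\mathcal B\mathcal D=\tfrac12(\Box_g+\mathrm{Ric}).
$$
The operators $L$ and $\Box_1$ are admissible, and
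$$
\mathcal BL=-\Box_1\mathcal W. \tag{5.1}
$$
Either of them may have growing modes. The next lemma makes this harmless.

**Lemma 5.1.** *Let $\operatorname{Im}\omega>0$ and $m\in\mathbb Z$. For $\sigma$ in a disc around $\omega$, there is a holomorphic family of operators $R(\sigma)$ on $\mathscr S_m$ with $\mathcal B(\sigma)R(\sigma)=I$. For a convergent family of black holes, the disc can be fixed, and $R_\epsilon(\sigma)$ is bounded on each $H_m^{s,k}$ with $s\ge s_0$, uniformly as $\epsilon\to0$.*

*Proof.* Let $\xi$ be a functional which annihilates the range of $\Box_1(\omega)$. Composing it with the projection onto azimuthal number $m$, we regard it as a distribution on $\mathbb R^3$ supported in $\Sigma$.

Suppose that $\xi$ also annihilates $\mathcal B(\omega)(S,0)$ for all smooth, compactly supported $S$. Extend $g$ slightly across $\mathcal H^+$ as a smooth stationary metric. Then $e^{i\omega\tau}\xi$ is a distributional Killing field of the extension, and it vanishes for $r<r_+$. Distributional Killing fields are smooth and are determined by their 1-jet at a point. So $\xi=0$.

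It follows that there are smooth, compactly supported $S_1,\dots,S_q$ such that the $\mathcal B(\omega)(S_i,0)$ form a basis of a complement of the range of $\Box_1(\omega)$. The kernel of $\Box_1(\omega)$ also has dimension $q$. Choose smooth, compactly supported functionals $\Lambda_1,\dots,\Lambda_q$ which separate it.

Given a 1-form $G$, consider the system
$$
\Box_1(\sigma)W+\sum_ic_i\,\mathcal B(\sigma)(S_i,0)=G,\qquad \Lambda_i(W)=0\quad(1\le i\le q).
$$
It is uniquely solvable at $\sigma=\omega$, hence also nearby, with holomorphic dependence on $\sigma$. Set $R(\sigma)G=\mathcal D(\sigma)W+\sum_i c_i(S_i,0)$. Regularity and uniformity follow from Proposition 3.1. ∎

**Lemma 5.2.** *Let $F$ be a generalised mode of type $(\omega,m)$, with $\operatorname{Im}\omega>0$ and $\mathcal BF=0$. Then $\mathcal E'u=F$ for some generalised mode $u$ of the same type.*

*Proof.* Write $F=\operatorname{Res}_{\sigma=\omega}e^{-i\sigma\tau}f(\sigma)$. Since $\mathcal BF=0$, the function $\mathcal B(\sigma)f(\sigma)$ is holomorphic at $\omega$. Replacing $f$ by $f-R\mathcal Bf$ therefore does not change $F$, and it arranges that $\mathcal B(\sigma)f(\sigma)=0$.

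For $\sigma\neq\omega$ near $\omega$, both $L(\sigma)$ and $\Box_1(\sigma)$ are invertible. By (5.1), $v(\sigma)=L(\sigma)^{-1}f(\sigma)$ satisfies $\mathcal W(\sigma)v(\sigma)=0$. Thus $\mathcal E'(\sigma)v(\sigma)=f(\sigma)$. Take $u=\operatorname{Res}_{\sigma=\omega}e^{-i\sigma\tau}v(\sigma)$. ∎

### 5.2 From growing modes to exact solutions

**Proposition 5.1.** *Let $(g,\phi)$ be a hairy black hole. Let $u$ be a generalised mode with $\mathcal E'u=0$ and $\lambda=\operatorname{Im}\omega>0$. Then, for $0<\beta<\min(\lambda,\kappa)$ and some $\tau_0$, there is a smooth solution of (1.1) on $\mathcal R$ which has properties 1 and 2 of Section 3.2 and satisfies, on $\Sigma$,*
$$
(\hat g,\hat\phi)=(g,\phi)+\operatorname{Re}u+O(e^{3\lambda\tau/2}). \tag{5.2}
$$

*Proof.* **Step 1: a formal solution.** Say that a finite sum of generalised modes has *order $j$* if all its frequencies have imaginary part $j\lambda$. The operator $\mathcal E$ is equivariant under diffeomorphisms and under the group generated by $A$. So the multilinear terms of its Taylor expansion at $z=(g,\phi)$ add types, and hence orders.

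Set $u_1=\operatorname{Re}u$. Suppose that real $u_1,\dots,u_{j-1}$ have been found, of orders $1,\dots,j-1$, such that the expansion of $\mathcal E(z+u_1+\dots+u_{j-1})$ starts at order $j$. Call its leading term $F_j$. The part of order $j$ of the Bianchi identity reads $\mathcal BF_j=0$, and this holds for each type separately. By Lemma 5.2, after taking real parts, there is a real $u_j$ of order $j$ with $\mathcal E'u_j=-F_j$.

We sum the series by Borel's method. Cut off $u_j$ to $\{\tau\le-S_j\}$, with $S_j$ so large that the result and its first $j$ time derivatives are bounded by $2^{-j}e^{(j-1)\lambda\tau}$ in $H^{j,j}$. The sum $u^{\rm app}$ satisfies
$$
u^{\rm app}=\operatorname{Re}u+O(e^{3\lambda\tau/2}),\qquad \mathcal E(z+u^{\rm app})=O(e^{\infty\tau})\quad\text{on }\Sigma .
$$

**Step 2: crossing the horizon.** Extend $z$ smoothly to $\Sigma'=\{r\ge r_+-\rho_0\}$, preserving its symmetries. Extend $u^{\rm app}$ by a Seeley extension operator. Call the sum $\bar z=(\bar g,\bar\phi)$. For small $\rho_0$ and very negative $\tau$, (3.1) shows that the inner boundary of $\mathbb R\times\Sigma'$ is spacelike, and that future-directed causal curves leave through it.

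The extension need not solve (1.1) for $r<r_+$. However, all derivatives of $\mathcal E(\bar z)$ are bounded, and they are $O(e^{\infty\tau})$ at $r=r_+$. Let $\chi$ be a cutoff in the variable $\rho\, e^{-\beta\tau}$, equal to $1$ for $\rho\ge-e^{\beta\tau}$ and to $0$ for $\rho\le-2e^{\beta\tau}$. Taylor's theorem gives
$$
\chi\,\mathcal E(\bar z)=O(e^{\infty\tau})\quad\text{on }\Sigma'.
$$

**Step 3: the correction.** For $\hat z=\bar z+w$, let
$$
W_a=\hat g_{ab}\,\hat g^{cd}\big(\hat\Gamma^b_{cd}-\bar\Gamma^b_{cd}\big)
$$
be the wave gauge 1-form of $\hat g$ relative to $\bar g$. We solve
$$
\mathcal E(\hat z)-\mathcal D_{\hat g}W=(1-\chi)\,\mathcal E(\bar z). \tag{5.3}
$$
This is a quasilinear system of the form
$$
\hat g^{ab}\partial_a\partial_bw=G(\tau,x,w,\partial w)+\mathcal F .
$$
Here $G$ vanishes for $(w,\partial w)=0$ and has uniformly bounded derivatives for small $(w,\partial w)$, while $\mathcal F=O(e^{\infty\tau})$.

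Take zero data for $w$ at $\tau=-S$. No boundary condition is needed. Let $E_{s,k}=\|w\|_{s,k}+\|\partial_\tau w\|_{s-1,k}$, computed on $\Sigma'$. As long as $E_{4,0}$ is small, the energy and Moser inequalities give
$$
E_{s,k}(\tau)\le C_{s,k}\int_{-S}^{\tau}e^{C_{s,k}(\tau-\tau')}\|\mathcal F(\tau')\|_{s-1,k}\,d\tau'\le C_{s,k,J}\,e^{J\tau}\qquad\text{for all }J>C_{s,k}.
$$
The constants do not depend on $S$. The case $(s,k)=(4,0)$ closes a continuity argument on $[-S,\tau_0]$, for a fixed, very negative $\tau_0$. Letting $S\to\infty$ along a subsequence, we obtain a smooth solution of (5.3) with $w=O(e^{\infty\tau})$.

**Step 4: the gauge condition.** The inner boundary of $\mathcal R$ has conormal $d(r+e^{\beta\tau})$. By (3.1) and $\beta<\lambda$, its squared length with respect to $\hat g$ is
$$
\frac{4\kappa}{n}(\beta-\kappa)\,e^{\beta\tau}+o(e^{\beta\tau}).
$$
This is negative after decreasing $\tau_0$. Since $\hat g^{r\tau}>0$ there, property 1 holds.

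On $\mathcal R$, the right-hand side of (5.3) vanishes. The Bianchi identity then gives $(\Box_{\hat g}+\mathrm{Ric}(\hat g))W=0$. By property 1, the energy of $W$ in $\mathcal R$ at time $\tau$ is at most $Ce^{C(\tau+S)}$ times its energy at time $-S$. Since $W=O(e^{\infty\tau})$, letting $S\to\infty$ gives $W=0$. Hence $\mathcal E(\hat z)=0$ on $\mathcal R$. ∎

### 5.3 Conclusion of the proof

Let $V=\partial_d^2U(\phi)$. It is stationary and axisymmetric. Moreover $V=\mu^2+O(r^{-2})$, with $\mu^2=\partial_d^2U(0)>0$. Since $U$ is even in $\phi_d$,
$$
\mathcal E'(0,\psi e_d)=\big(0,\ (\Box_g\psi-V\psi)e_d\big).
$$
Theorem 1 provides a growing mode $\psi$, with frequency $\omega$. Proposition 5.1 then provides a solution with
$$
\hat\phi=\phi+(\operatorname{Re}\psi)\,e_d+O(e^{3\lambda\tau/2}).
$$

It remains to check property 3. Let $\mathsf E\subset e_d^\perp$ be the span of the values of $\phi$, and let $q=\dim\mathsf E$. The components of $\phi$ are bounded, while $\operatorname{Re}\psi$ is not. So there are $q+1$ points in $\{r>r_+\}$ at which the values of $\phi+(\operatorname{Re}\psi)e_d$ form a basis of $\mathsf E\oplus\mathbb Re_d$.

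Translate these points by $-S$ in time, where $S$ is a large multiple of $2\pi/\operatorname{Re}\omega$. This acts on $\phi$ by a rotation of $\mathsf E$, and it multiplies $\operatorname{Re}\psi$ by $e^{-\lambda S}$. The determinant of the values of $\hat\phi$ at the new points, projected to $\mathsf E\oplus\mathbb Re_d$, is therefore $e^{-\lambda S}(c'+o(1))$ with $c'\neq0$.

So these $q+1$ values are linearly independent for large $S$, and this is an open condition. On the other hand, every field $O\,\Psi^*\phi$ takes its values in a subspace of dimension $q$. Property 3 follows, with $\mathcal K$ any compact neighbourhood of the translated points. ∎

## 6 Proof of Theorem 3

A *bifurcating family* is a family of hairy black holes $(g_\epsilon,\phi_\epsilon)$, for potentials $U_\epsilon\to U$ in $C^\infty_{\rm loc}$, such that:

- $(g_\epsilon,\phi_\epsilon)$ converges to $(g_0,0)$ in the sense of Section 3.3, where $g_0$ is a Kerr metric with $0<|a|<M$;
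- $\epsilon^{-1}\phi_\epsilon\to\phi_*$ in $C^1_{\rm loc}$, with $\phi_*\not\equiv0$.

This is the situation of the Einstein–Klein–Gordon solutions of [1]. Convergence is obtained there in weighted Hölder norms, and is upgraded to all derivatives by elliptic regularity. We use only the two properties just listed.

**Theorem 3** (detailed version). *Let $(g_\epsilon,\phi_\epsilon)$ be a bifurcating family. For every $J\geq1$ there is an $\epsilon_J>0$ such that the following hold for $0<\epsilon<\epsilon_J$.*

1. *The linearisation of (1.1) at $(g_\epsilon,\phi_\epsilon)$ has generalised mode solutions with $\operatorname{Im}\omega>0$, for $J$ different azimuthal numbers. None of them is generated by an infinitesimal diffeomorphism or internal rotation.*
2. *The solution $(g_\epsilon,\phi_\epsilon)$ is nonlinearly unstable. Property 3 holds with the same $c_0$ when $(g,\phi)$ is replaced by any other hairy black hole, including any Kerr solution.*

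*Proof.* **Step 1: an invariant.** Let $I_1=C_{abcd}C^{abcd}$ and $I_2=C_{abcd}\,{}^*C^{abcd}$ be the quadratic invariants of the Weyl tensor. Define the 3-form
$$
\Xi(g,\phi)=d|\phi|^2\wedge dI_1\wedge dI_2 .
$$
On a hairy black hole, the three functions involved are annihilated by $T$ and $\Phi$. Hence $\Xi=0$. It follows that the linearisation $\Xi'$ vanishes on infinitesimal diffeomorphisms and internal rotations.

On Kerr, $I_1\pm iI_2=48M^2(r-ia\cos\theta)^{-6}$, with the sign depending on the orientation. Since $a\ne0$, we have $dI_1\wedge dI_2\neq0$ off the axis.

**Step 2: a mode on Kerr.** The matrices $A$ and $\nabla^2U(0)$ commute. Choose a joint eigenvector $e\in\mathbb C^d$ such that $e\cdot\phi_*\not\equiv0$, the product being extended bilinearly. Write $Ae=im_ee$ and $\nabla^2U(0)e=\mu^2e$.

For each large $m_1$, Theorem 1 gives a growing mode $\psi$ of $\Box_{g_0}-\mu^2$, of type $(\omega_1,m_1)$. Then $u_0=(0,\psi e)=e^{-i\omega\tau}v$ is a mode of $L_0$, of type
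$$
(\omega,m)=(\omega_1-m_e\Omega_H,\ m_1-m_e).
$$
We take $m_1$ so large that $m\neq0$.

By unique continuation, $\psi$ is non-zero on a dense set. So $q_0=(e\cdot\phi_*)\psi$ does not vanish identically. It satisfies $Tq_0=-i\omega q_0$. Contracting with $T$, we find
$$
dq_0\wedge dI_1\wedge dI_2\not\equiv0. \tag{6.1}
$$

**Step 3: persistence.** The function
$$
f(\sigma)=(\sigma-\omega)^{-1}L_0(\sigma)v
$$
is a polynomial in $\sigma$. Its tensor component vanishes, because $L_0$ decouples at $\phi=0$. Hence $\mathcal B_\epsilon(\sigma)f(\sigma)$ is the product of its scalar component with $d\phi_\epsilon$, and tends to $0$ in every $H^{s,k}$.

With $R_\epsilon$ as in Lemma 5.1, set
$$
f_\epsilon=f-R_\epsilon\mathcal B_\epsilon f .
$$
This is holomorphic in a fixed disc around $\omega$. It satisfies $\mathcal B_\epsilon f_\epsilon=0$, and it converges to $f$.

In that disc, choose a circle around $\omega$ on which $L_0(\sigma)$ and $\Box_{1,0}(\sigma)$ are invertible. By Proposition 3.1(b), the same is true for small $\epsilon$, with uniform bounds. On the circle, put $v_\epsilon=L_\epsilon^{-1}f_\epsilon$. Then
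$$
v_\epsilon-\frac{v}{\sigma-\omega}=L_\epsilon(\sigma)^{-1}\Big(f_\epsilon-\frac{L_\epsilon(\sigma)v}{\sigma-\omega}\Big)\longrightarrow0
$$
in every $H^{s,k}$. By (5.1), we also have $\mathcal W_\epsilon(\sigma)v_\epsilon(\sigma)=0$. Therefore
$$
u_\epsilon=\frac1{2\pi i}\oint e^{-i\sigma\tau}v_\epsilon(\sigma)\,d\sigma
$$
satisfies $\mathcal E_\epsilon'u_\epsilon=0$ and converges to $u_0$ in $C^\infty_{\rm loc}$. It is a finite sum of generalised modes with azimuthal number $m$ and frequencies inside the circle. Each summand solves the linearised equations.

In $\Xi'_\epsilon u_\epsilon$, the terms coming from the variation of the metric contain the factor $d|\phi_\epsilon|^2=O(\epsilon^2)$. So
$$
\epsilon^{-1}\Xi_\epsilon'u_\epsilon\longrightarrow2\,dq_0\wedge dI_1\wedge dI_2 .
$$
By (6.1), for small $\epsilon$ at least one summand $u$ of $u_\epsilon$ has $\Xi'_\epsilon u\not\equiv0$. Repeating the argument for $J$ values of $m_1$ proves statement 1.

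**Step 4: the nonlinear solution.** Apply Proposition 5.1 to $u$, and let $\lambda$ be its growth rate. By (5.2),
$$
\Xi(\hat g,\hat\phi)=\operatorname{Re}\Xi'_\epsilon u+O(e^{3\lambda\tau/2}).
$$
The form $\Xi'_\epsilon u$ is a non-zero generalised mode with $m\neq0$, so a rotation changes its phase arbitrarily. Hence, on some sphere $\{r=r_1\}$ with $r_1>r_+$, the supremum of $|\operatorname{Re}\Xi'_\epsilon u|$ at time $\tau$ is at least $ce^{\lambda\tau}$ for all sufficiently negative $\tau$.

Thus $\Xi(\hat g,\hat\phi)\neq0$ at some point of $\mathcal R\cap\{r>r_+\}$. Let $\mathcal K$ be a compact neighbourhood of that point. The value of $\Xi$ there depends continuously on the 3-jet of $(g,\phi)$. Since $\Xi$ vanishes on every hairy black hole in every gauge, statement 2 follows. ∎

## Appendix A. Proof of Proposition 3.1

We follow [24, 27], using axisymmetry to make the problem elliptic outside the horizon. Throughout, $m$ is fixed and $\sigma$ ranges over a compact set.

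**1. The form of the operator.** In regular coordinates, the inverse metric is $\gamma^{ij}\partial_i\partial_j$ plus terms with smooth coefficients, each containing a factor $T$ or $\Phi$. On sections of type $(\sigma,m)$, these factors act as operators of order zero. So $\mathcal P(\sigma)$ agrees with an operator which is elliptic for $\rho>0$.

Near $\rho=0$, choose angular coordinates which are constant along the gradient lines of $r$. After multiplication by a positive function, the operator becomes
$$
\mathcal P(\sigma)=\rho\,\partial_\rho^2+B\,\partial_\rho+\Delta_\rho+B_1,\qquad B|_{\rho=0}=B_0-\frac{i(\sigma-m\Omega_H)}{\kappa}. \tag{A.1}
$$
Here $\Delta_\rho$ is the Laplacian of a smooth family of metrics on $S^2$, and $B_1$ is a tangential operator of first order. The matrix $B_0$ is independent of $(\sigma,m)$, and $B_0=1$ for scalar functions.

Hence, for $\operatorname{Im}\sigma\ge-1$, we have $\operatorname{Re}B\ge-b_0$ on a thin collar $\{\rho<\rho_1\}$, where $b_0$ is independent of $(\sigma,m)$. Fix $s_0>b_0+3$.

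**2. The estimate at the horizon.** Let $v\in H^{s+1}$ be supported in the collar. Put
$$
w=\partial_\rho^{s-1}v,\qquad \mathsf R=\|\mathcal P(\sigma)v\|_{H^{s-1}}+\|v\|_{H^{s-1}} .
$$
In this step, $\nabla$ is the tangential derivative, a prime denotes $\partial_\rho$, and unlabelled norms are ordinary $L^2$ norms.

Apply $\partial_\rho^{s-2}$ to (A.1) and use elliptic estimates on the spheres. This gives
$$
\|\nabla^2\partial_\rho^{s-2}v\|\le C\rho_1\|w'\|+C\mathsf R .
$$
Apply the inequality $\|f'\|^2\le2\|f\|\,\|f''\|$, valid on a half-line, to each spherical harmonic. This gives
$$
\|\nabla w\|^2\le C\rho_1\|w'\|^2+C\mathsf R\|w'\| .
$$

Now apply $\partial_\rho^{s-1}$ to (A.1). We obtain
$$
\rho w''+(s-1+B)w'+\Delta_\rho w=\mathsf F,\qquad \|\mathsf F\|\le C\big(\mathsf R+\|\nabla w\|+\|\nabla^2\partial_\rho^{s-2}v\|\big).
$$
Pair this with $w'$ and take real parts. The first term contributes $-\frac12\|w'\|^2$. The Laplacian contributes the non-negative boundary term $\frac12\int_{\rho=0}|\nabla w|^2$, up to an error $O(\|\nabla w\|^2+\|\nabla w\|\|w'\|)$. Therefore
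$$
\big(s-\tfrac32-b_0\big)\|w'\|^2\le C\rho_1^{1/2}\|w'\|^2+C\mathsf R\|w'\|+C\mathsf R^2 .
$$
For small $\rho_1$, we conclude that $\|w'\|+\|\nabla w\|\le C\mathsf R$.

For $i\le s-2$, elliptic estimates on the spheres give
$$
\|\partial_\rho^iv\|_{L^2H^{s-i}}\le C\|\partial_\rho^{i+2}v\|_{L^2H^{s-i-2}}+C\mathsf R .
$$
By downward induction on $i$, we obtain $\|v\|_{H^s}\le C\mathsf R$.

**3. The global estimate.** At infinity, $\mathcal P(\sigma)$ tends to a constant coefficient operator. After diagonalisation, its entries are $\Delta+(\sigma+\omega_j)^2-\mu_j^2$, with $\omega_j$ real and $\mu_j\ge0$. These are invertible on Sobolev spaces when $\operatorname{Im}\sigma>0$. For $\Box_g-V$, the limit is also invertible near $(-\mu,\mu)$. Conjugation by $\langle x\rangle^k$ does not change the limit.

Combine this with Step 2, interior elliptic estimates and interpolation. For some $R$ and all $v\in H_m^{s+1,k}$,
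$$
\|v\|_{s,k}\le C\big(\|\mathcal P(\sigma)v\|_{s-1,k}+\|v\|_{L^2(r\le R)}\big). \tag{A.2}
$$
The constants are uniform along a convergent family.

**4. The Fredholm property.** The covector $d\tau$ is uniformly timelike, and no causal curve enters the exterior through $\mathcal H^+$. So solutions of the Cauchy problem for $\mathcal P$ grow at most like $e^{C_{s,k}\tau}$ in $H^{s,k}\times H^{s-1,k}$. By the Laplace transform, $\mathcal P(\sigma)$ is bijective between the spaces in (a) when $\operatorname{Im}\sigma>C_{s,k}$.

Using this at the levels $s$ and $s+1$, we see that $H_m^{s+1,k}$ is dense in the domain. Thus (A.2) holds on the whole domain. It implies that the kernel is finite-dimensional and the range is closed. The index is constant on connected sets of frequencies, so it is zero. The analytic Fredholm theorem gives the meromorphic inverse.

As $(s,k)$ increases, the kernel can only shrink. By density, the annihilator of the range can only grow. Since the index is always zero, neither of them changes. If $\mathcal P(\sigma)v\in\mathscr S$, we can therefore solve the same equation in every $H^{s,k}$, and the solution differs from $v$ by an element of the kernel, which lies in $\mathscr S$. This proves (a).

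**5. Convergent families.** If (b) failed, there would be $\epsilon_i\to0$, $\sigma_i\to\sigma$ and $v_i$ with
$$
\|v_i\|_{s,k}=1,\qquad \mathcal P_{\epsilon_i}(\sigma_i)v_i\to0 .
$$
By (A.2) and Rellich's theorem, a subsequence would converge weakly to a non-zero element of $\ker\mathcal P_0(\sigma)$. This is a contradiction. Surjectivity follows since the index is zero. The same argument applies with finitely many additional unknowns and conditions. ∎
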